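\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
\newtheorem*{thmB}{Theorem \ref{thm:genus}}
\newtheorem*{thmC}{Theorem \ref{thm:3mfd}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Pcl}{\mathcal{P}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\scl}{\mathrm{scl}}
\newcommand{\PSL}{\mathrm{PSL}_2(\C)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\genus}{genus}

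\title{A Universal Gap in scl for Kleinian Groups and $3$-Manifold Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that one constant is a spectral gap for stable commutator length (scl) in all Kleinian groups: if $g$ lies in the commutator subgroup of a discrete subgroup of $\PSL$, then $\scl(g)=0$ or $\scl(g)\geq 1/500$. So in a hyperbolic $3$-manifold, small scl forces large torsion in homology.

The same gap holds for all compact orientable $3$-manifolds with empty or toroidal boundary whose JSJ tori separate, in particular for all link groups and all homology spheres. It fails if non-separating JSJ tori are allowed. We also prove that the scl of a short geodesic equals its rational genus up to a factor that tends to $1$, uniformly in the manifold.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with commutator subgroup $G'$. Write $\cl(g)$ for the least number of commutators whose product is $g\in G'$. The growth rate $\scl(g)=\lim_n \cl(g^n)/n$ is the \emph{stable commutator length} of $g$. If $G=\pi_1(X)$, it records how much Euler characteristic a surface in $X$ must spend for each time that its boundary runs around the loop $g$. As in \cite{Heuer}, we call $C>0$ a \emph{gap} for $G$ if no $g\in G'$ has $0<\scl(g)<C$.

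Heuer \cite{Heuer} proved that $1/2$ is a gap for every right-angled Artin group, and hence for every special group. One constant serves the whole class. Fundamental groups of finite volume hyperbolic $3$-manifolds are in general only \emph{virtually} special \cite{AgolHaken,Wise}, and for them the situation has looked quite different. Every closed oriented $3$-manifold group has a gap \cite{CalLength,CH3}, but the known bounds degenerate as the manifold acquires short geodesics. Indeed the core of $p/q$-surgery on the figure-eight knot has $\scl\leq 1/(2|p|)$, if scl is extended by homogeneity to elements with a power in $G'$. For this extended scl the gap must depend on the manifold.

That core has order $|p|$ in homology. In the first part of this paper we prove that nothing else can make scl small.

\begin{thmA}
Let $\Gamma<\PSL$ be discrete and let $g\in\Gamma'$. Then $\scl(g)=0$ or $\scl(g)\geq 1/500$. If $\Gamma$ is torsion-free and $g\neq 1$, then $\scl(g)\geq 1/500$.
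\end{thmA}

Nothing is assumed about volume, injectivity radius or finite generation. The idea is as follows. A short geodesic $\gamma$ lies in a wide tube, and a surface bounding $\gamma$ crosses the tube like a helicoid. Part of its area comes from the length of $\gamma$. This part was measured by Calegari \cite{CalLength}, and it may be arbitrarily small. The other part comes from the twisting of the helicoid. The twisting is not determined by the tube, because the surface may cross $\gamma$. But Poincar\'e duality in the ambient manifold determines it, and if $g\in\Gamma'$ then length and twisting together form a non-zero \emph{integral} class on the boundary of the tube. J{\o}rgensen's inequality says that such a class is long.

The tube also identifies scl with a topological invariant. Let $\|\gamma\|$ be the rational genus of the knot $\gamma$ in the sense of Calegari--Gordon \cite{CG}.

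\begin{thmB}
Let $\gamma$ be a primitive closed geodesic of length $\ell<1/16$ in an orientable hyperbolic $3$-manifold of finite volume. If $\gamma$ has finite order in homology, then
\[
(1-4\sqrt{\ell})\,\|\gamma\|\leq \scl(\gamma)\leq\|\gamma\|.
\]
\end{thmB}

In the second part we combine these estimates with the JSJ decomposition.

\begin{thmC}
Let $M$ be a compact connected orientable $3$-manifold whose boundary is empty or a union of tori. Suppose that all JSJ tori of the prime summands of $M$ separate. Then every $g\in\pi_1(M)'$ has $\scl(g)=0$ or $\scl(g)\geq 1/500$.
\end{thmC}

We list some consequences and limits of these results.
\begin{itemize}
\item Theorem \ref{thm:3mfd} applies to all rational homology spheres and all link exteriors in them. For links in $S^3$ and for integral homology spheres $H_1$ is torsion-free, so the gap also holds for the extended scl.
\item If $g\neq1$ lies in a torsion-free Kleinian group and has order $d$ in homology, then $\scl(g)\geq 1/(500d)$. The surgery example shows that the dependence on $d$ is optimal. In particular, if $g^N$ is a product of $k$ commutators then $d\geq N/(500k)$.
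\item In a hyperbolic integral homology sphere or a hyperbolic link complement in $S^3$, every closed geodesic of length $\ell$ has $\scl\geq 1/2-2\sqrt\ell$. So the gap of special groups reappears at short geodesics, and here $1/2$ is sharp (Corollary \ref{cor:half}).
\item There is no gap common to \emph{all} closed $3$-manifold groups (Example \ref{exmp:nonsep}).
\item We do not determine the optimal constant in Theorems \ref{thm:main} and \ref{thm:3mfd}, and we expect it to be much larger than $1/500$.
\end{itemize}

\subsection{Organisation}
Section \ref{sec:background} recalls facts about scl and discusses earlier work. Section \ref{sec:marked} introduces marked surfaces and draws consequences from J{\o}rgensen's inequality. Section \ref{sec:gaps} contains the area estimates and Theorem \ref{thm:main}. Section \ref{sec:genus} compares scl with rational genus. Section \ref{sec:jsj} recalls the JSJ decomposition, and Section \ref{sec:3mfd} proves Theorem \ref{thm:3mfd}.

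\section{Stable Commutator Length and Surfaces}\label{sec:background}

\subsection{Admissible Surfaces and Quasimorphisms}
Surfaces are oriented, and homology has integer coefficients unless stated otherwise. For a compact surface $S$, let $\chi^-(S)$ be the Euler characteristic of what remains after discs and spheres are discarded.

We use the following facts from \cite[Chapter 2]{Calscl}. Set $\scl(g)=\scl(g^d)/d$ if $g^d\in G'$ and $d\geq 1$, and $\scl(g)=\infty$ if there is no such $d$. If $G=\pi_1(X)$, then
\[
\scl(g)=\inf \frac{-\chi^-(S)}{2n},
\]
where $S\to X$ ranges over the \emph{admissible surfaces}: those whose boundary maps to the loop $g$ with total degree $n\geq1$. The same formula defines scl of a formal sum of loops. We write $\scl_X$ when $X$ needs to be specified.

Homomorphisms do not increase scl. By Bavard duality \cite{Bavard}, the scl of a null-homologous sum of loops is determined by the values which homogeneous quasimorphisms take on it. These are class functions, and they restrict to homomorphisms on amenable subgroups. Hence scl vanishes on the commutator subgroup of an amenable group. Also, a sum of loops in a torus $T\subset X$ may be replaced by its class in $H_1(T)$, and $\scl_X$ extends to a seminorm on $H_1(T;\Q)$ with values in $[0,\infty]$.

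We need one standard consequence of Poincar\'e duality.

\begin{lemma}\label{lem:half}
Let $T$ be a torus in the boundary of an oriented $3$-manifold $W$, not necessarily compact. Any two classes in the kernel of $H_1(T)\to H_1(W)$ have intersection number zero. So this kernel has rank at most one.
\end{lemma}

\subsection{Known Gaps and Related Work}
The following results are closest to ours.
\begin{itemize}
\item Free groups \cite{DH} and right-angled Artin groups \cite{Heuer} have gap $1/2$. Each hyperbolic group has a gap, which depends on the group \cite{CF}.
\item In a hyperbolic $n$-manifold, geodesics of length greater than $\epsilon$ have scl at least some $\delta(\epsilon,n)>0$ \cite[Theorem C]{CalLength}. Proposition \ref{prop:thick} is an explicit version of this in dimension three.
\item Chen--Heuer \cite{CH3} prove that each closed oriented $3$-manifold group has a gap, depending on the manifold. Our second part follows their division into cases along the JSJ decomposition.
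\item Hyperbolic $2$-orbifolds have a uniform gap relative to the boundary \cite{CH2}.
\item Knots of rational genus less than $1/402$ are classified in \cite{CG}.
\end{itemize}

Several of our tools are classical. Meyerhoff \cite{Meyerhoff} obtained tubes from J{\o}rgensen's inequality and a lattice argument of Zagier. The involution used in Lemma \ref{lem:axes} is a device from the work of J{\o}rgensen and Gehring--Martin \cite{GM}. The relation between boundary length and orthogeodesics in Proposition \ref{prop:thick} is a weak form of an inequality of Bavard \cite{BavardAnn}. Proposition \ref{prop:cusp} is the estimate behind the Gromov--Thurston $2\pi$-theorem; see \cite{AgolDehn,Lackenby,CalLength}. Linking numbers have been used to relate geometry to torsion in homology by Guth \cite{Guth}, for Margulis tubes, and by Zung \cite{Zung}.

\section{Marked Surfaces and Axes}\label{sec:marked}

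Let $\Gamma<\PSL$ be discrete. The underlying space $O$ of $\HH^3/\Gamma$ is an oriented $3$-manifold. We refer to \cite{Maskit} for basic facts on Kleinian groups. Write $\ell(g)$ for the translation length of $g$.

Call $p\in\partial\HH^3$ \emph{cuspidal} if its stabiliser $\Gamma_p$ is non-trivial and all its non-trivial elements are parabolic. Call $p$ \emph{axial} if it is an endpoint of the axis $L_p$ of a loxodromic element of $\Gamma$, and no element of $\Gamma$ exchanges the ends of $L_p$. By discreteness, an element of $\Gamma$ which fixes one end of $L_p$ fixes both. So if $p$ is axial, then $\Gamma_p$ is the stabiliser of $L_p$, and the other end of $L_p$ is neither cuspidal nor in the orbit $\Gamma p$. In both cases $\Gamma_p$ is abelian.

Fix a point $\xi$ which is axial or cuspidal. Let $\Pcl$ be the union of $\Gamma\xi$ with the set of all cuspidal points.

\subsection{Marked Surfaces}

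\begin{defn}
A \emph{marked surface} is a compact surface $S$ together with the following data for each component: a homomorphism from its fundamental group to $\Gamma$, called the holonomy, and an equivariant labelling of the boundary components of its universal cover by points of $\Pcl$.

It is \emph{reduced} if every component has non-empty boundary and negative Euler characteristic, and each lift of each essential embedded arc has different labels at its two ends.
\end{defn}

Let $p\in\Pcl$. Suppose that a component of $\partial S$ has a lift with label $hp$, where $h\in\Gamma$, and let $b$ be the holonomy along this lift. Then $h^{-1}bh\in\Gamma_p$. This element does not depend on the choices, as $\Gamma_p$ is abelian. Let $\partial_pS\in\Gamma_p$ be the product of these elements over all such components of $\partial S$. For example, an admissible surface of degree $n$ for $g\in\Gamma_\xi$ is a marked surface with $\partial_\xi S=g^n$.

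\begin{lemma}\label{lem:reduce}
For every marked surface $S$ there is a reduced marked surface $S_0$, possibly empty, with $-\chi(S_0)\leq-\chi^-(S)$ and $\partial_pS_0=\partial_pS$ for all $p\in\Pcl$.
\end{lemma}

\begin{proof}
Suppose that an essential embedded arc in a component of negative Euler characteristic has the same label $p$ at both ends of a lift. Cut along it. The old boundary segments on each new boundary line all have the same label, so the result is marked. No disc is created, and $-\chi^-$ drops by one. The new boundary traverses the arc once in each direction and $\Gamma_p$ is abelian, so $\partial_p S$ is unchanged. Repeat this as long as possible.

Now discard closed components, discs and annuli. The first two contribute nothing to any $\partial_pS$. The two boundary curves of an annulus with equal labels cancel. An annulus with different labels has trivial holonomy, because no non-trivial element of $\Gamma$ fixes two points of $\Pcl$.
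\end{proof}

A reduced marked surface can be \emph{pleated} in the usual way \cite[Sections 3.9 and 8.8]{Thurston}. Cut $S$ into hexagons along essential arcs. Each lifted hexagon sees three distinct labels, and we replace it by the ideal triangle in $\HH^3$ with these vertices. Gluing the triangles gives a hyperbolic metric on the interior of $S$. The holonomy around an end shifts the horospheres centred at its label by its translation length. If this length is zero, the end is a cusp. Otherwise the completion adds a closed geodesic of this length.

We keep the name $S$ for the completion. It has area $-2\pi\chi(S)$. There is an equivariant $1$-Lipschitz map $\tilde f\colon\tilde S\to\HH^3$, covering a map $f\colon S\to O$, such that:
\begin{itemize}
\item $\tilde f$ is isometric on each triangle, and the triangles are locally finite in the interior;
\item a boundary line with label $p$ is mapped isometrically onto $L_p$;
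\item rays going out a lifted cusp with label $p$ are eventually mapped to rays ending at $p$.
\end{itemize}
So a cusp of $S$ with a cuspidal label goes out the corresponding cusp of $O$, while a cusp with an axial label approaches the image of $L_\xi$.

\subsection{Axes and J{\o}rgensen's Inequality}\label{subsec:axes}
Suppose that $\xi$ is axial. Use the upper half space model, with $L=L_\xi$ running from $0$ to $\xi=\infty$. Define
\begin{align*}
\Lambda&=\{z\in\C \mid (w\mapsto e^zw)\in\Gamma_\xi\},&
\ell&=\min\{|\re z| \mid z\in\Lambda,\ \re z\neq0\},\\
R&=\tfrac12\inf\{\dist(L,hL)\mid h\in\Gamma\smallsetminus\Gamma_\xi\},&
\tau&=\min\{|z| \mid z\in\Lambda,\ \re z\neq0\}.
\end{align*}
Then $\Lambda$ is a lattice containing $2\pi i$, and $\ell$ is the length of the closed geodesic $\gamma=L/\Gamma_\xi$. For $0<r<R$ the closed $r$-neighbourhood $V_r$ of $\gamma$ in $O$ is a solid torus, and $H_1(\partial V_r)=\Lambda$. The map to $H_1(V_r)=\Z$ is $z\mapsto\re z/\ell$.

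J{\o}rgensen's inequality \cite{Jorgensen} states that if $a$ and $b$ generate a discrete non-elementary group, then $|\tr^2a-4|+|\tr[a,b]-2|\geq1$.

\begin{lemma}\label{lem:axes}
\begin{enumerate}
\item $\cosh^2R\geq \tau^{-2}-7/12$.
\item Let $l,l'\subset\HH^2$ be geodesics at distance $d>0$. Suppose that a $1$-Lipschitz map $l\cup l'\to\HH^3$ sends them isometrically onto distinct $\Gamma$-translates of $L$. Then
\[
1+\frac{2}{\sinh^2(d/2)}\leq\cosh(\sqrt{18}\,\tau).
\]
\item If $\ell\leq1$ then $\tau^2\leq4\pi\ell/\sqrt3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in\Lambda$ realise $\tau$, and let $a\in\Gamma_\xi$ be the corresponding loxodromic element. Put $\beta=\tr^2a-4=4\sinh^2(z/2)$ and $s=|\beta|$. Then $s\leq4\sinh^2(\tau/2)$.

For $k=(k_{ij})\in\PSL$ put $x(k)=k_{12}k_{21}$, so that $k_{11}k_{22}=1+x(k)$. Fix $h\in\Gamma\smallsetminus\Gamma_\xi$, and let $k\in\PSL$ be any element with $kL=hL$. Then $k$ is $h$ times a diagonal or antidiagonal matrix. So $x=x(k)$ equals $x(h)$ or $-1-x(h)$, and both values occur. Also $b=kak^{-1}=ha^{\pm1}h^{-1}$ lies in $\Gamma$.

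The lines $L$ and $hL$ share no endpoint. Hence $\langle a,b\rangle$ is non-elementary and all entries of $k$ are non-zero. Multiplying $k$ on the right by a diagonal matrix changes neither $b$ nor $x$, and in this way we obtain an element $j$ of trace zero. It is an involution which conjugates $a$ to $b$. So $\langle a,j\rangle$ contains $\langle a,b\rangle$ with index at most two, and is discrete. A computation gives
\[
\tr[a,j]=\tr(ab^{-1})=2-\beta x,\qquad \tr[ab^{-1},a]=\tr[a,b]=2+\beta^2x(1+x).
\]
J{\o}rgensen's inequality for the pairs $(a,j)$ and $(ab^{-1},a)$ yields
\begin{equation}\label{eq:jorg}
s(1+|x|)\geq1,\qquad 2s^2|x|^2+(s^2+4s)|x|\geq1 .
\end{equation}
Let $c(t)$ be the point of $L$ at height $e^t$. We have
\begin{equation}\label{eq:dist}
2\cosh\dist(c(t),kc(t'))=|k_{11}|^2e^{t'-t}+|k_{22}|^2e^{t-t'}+|k_{12}|^2e^{-t-t'}+|k_{21}|^2e^{t+t'}.
\end{equation}

(1) Minimising \eqref{eq:dist} gives $\cosh\dist(L,hL)=|x(h)|+|1+x(h)|$. By the first inequality in \eqref{eq:jorg}, each summand is at least $1/s-1$. So $\cosh2R\geq2/s-2$, that is, $\cosh^2R\geq1/s-1/2$. Since $1/\sinh^2y\geq1/y^2-1/3$, we have $1/s\geq\tau^{-2}-1/12$.

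(2) Parametrise $l$ and $l'$ by arc length from the feet of their common perpendicular, in the same direction. We may translate by $\Gamma$, reverse both parameters and rescale the upper half space. So we may assume that $l(t)$ maps to $c(t)$ and that $l'(t)$ maps to $kc(t)$, with $k$ as above. In the plane,
\[
2\cosh\dist(l(t),l'(t))=2\cosh^2t\cosh d-2\sinh^2t\sim e^{2|t|}\sinh^2(d/2)\qquad(t\to\pm\infty).
\]
Comparison with \eqref{eq:dist} gives $|k_{12}|,|k_{21}|\leq\sinh(d/2)$. Hence $|x|\leq\sinh^2(d/2)$.

We also have $1/|x|\leq s^2+9s/2$. This is clear if $s|x|\geq1/4$, and otherwise it follows from the second inequality in \eqref{eq:jorg}. As $s\leq2\cosh\tau-2$, we conclude that
\[
1+\frac{2}{\sinh^2(d/2)}\leq1+9s+2s^2\leq4\cosh2\tau+2\cosh\tau-5\leq\cosh(\sqrt{18}\,\tau).
\]
The last step compares power series, using $4^{m+1}+2\leq18^m$ for $m\geq1$.

(3) Choose $\lambda\in\Lambda$ with $\re\lambda=\ell$. The lattice $\Z\lambda+2\pi i\Z$ has covolume $2\pi\ell$. By Hermite's bound it contains $z\neq0$ with $|z|^2\leq4\pi\ell/\sqrt3$. Since $|z|<2\pi$, we have $\re z\neq0$.
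\end{proof}

\section{Gaps via Linking}\label{sec:gaps}

\subsection{Three Area Estimates}
The first estimate is useful when $\tau$ is not small.

\begin{prop}\label{prop:thick}
If $\xi$ is axial, every marked surface $S$ satisfies $-\chi^-(S)/2\geq\ell(\partial_\xi S)/(51\tau)$.
\end{prop}

\begin{proof}
We may assume that $S$ is reduced and pleated. Its geodesic boundary has total length at least $\ell(\partial_\xi S)$. Since $12\sqrt{18}<51$, it suffices to show that the boundary of each component $\Sigma$ has length at most $6\sqrt{18}\,\tau|\chi(\Sigma)|$.

Suppose that $\Sigma$ has geodesic boundary. View $\tilde\Sigma$ as a convex subset of $\HH^2$, and divide it into the Voronoi cells of its boundary lines. The cells of two lines $l,l'$ share at most one edge, which lies on the geodesic equidistant from $l$ and $l'$. Choose a point inside each edge equivariantly, and join it to $l$ and $l'$ by shortest paths. The resulting arcs in $\Sigma$ are embedded, disjoint, essential and pairwise non-parallel. So there are at most $3|\chi(\Sigma)|$ orbits of edges.

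As $S$ is reduced, the lines $l,l'$ belonging to an edge have different labels. They therefore map to distinct translates of $L$. Let $d$ be their distance. The equidistant geodesic projects orthogonally onto an interval of $l$ whose length $w$ satisfies $\sinh(w/2)\sinh(d/2)=1$. Thus $\cosh w=1+2/\sinh^2(d/2)$, and $w\leq\sqrt{18}\,\tau$ by Lemma \ref{lem:axes}(2).

The perpendicular ray from a point of $l$ leaves the cell of $l$ unless it goes out a cusp, which happens for only countably many points. So the projections of the edges cover $\partial\Sigma$ up to a null set. Each edge has two projections, and the bound follows.
\end{proof}

If $\xi=\infty$ is cuspidal, then $\Gamma_\xi$ is a group of translations of $\C$. We write $|a|$ for the Euclidean length of $a\in\Gamma_\xi$.

\begin{prop}\label{prop:cusp}
Let $\xi$ be cuspidal and let $1\neq a\in\Gamma_\xi$. Every marked surface $S$ satisfies $-\chi^-(S)/2\geq|\partial_\xi S|/(4\pi|a|)$.
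\end{prop}

\begin{proof}
Let $S$ be reduced and pleated. Use coordinates $(w,y)\in\C\times(0,\infty)$, and let $B=\{y\geq y_0\}$ for a generic $y_0>|a|$. By Shimizu's lemma, $B/\Gamma_\xi$ embeds in $O$ and is disjoint from small neighbourhoods of the other cusps. So the boundary of $C=f^{-1}(B/\Gamma_\xi)$ has total class $\pm\partial_\xi S$ in $\Gamma_\xi$.

For a unit complex number $\eta$, the form $\alpha=\re(\eta\,dw)/y$ has $|d\alpha|=1$ and $|\alpha|=1$. Cut off the cusps of $C$ along horocycles whose lengths tend to zero, and apply Stokes' theorem. For a suitable $\eta$ this gives $-2\pi\chi(S)\geq\area(C)\geq|\partial_\xi S|/y_0$. Now let $y_0\to|a|$.
\end{proof}

Let $\xi$ be axial again, and let $S$ be reduced and pleated. For almost every $r\in(0,R)$, the set $f^{-1}(\partial V_r)$ is a finite union of disjoint circles in the interior of $S$. We only use such $r$. If $C$ is a union of components of $f^{-1}(V_r)$, let $v(C)\in\Lambda$ be the total class of its boundary circles on $\partial V_r$, oriented as the boundary of $S\smallsetminus C$.

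\begin{lemma}\label{lem:tube}
We have $\area(C)\geq(\cosh r-1)\,|v(C)|$.
\end{lemma}

\begin{proof}
In cylindrical coordinates about $L$ the metric is $d\rho^2+\sinh^2\!\rho\,d\theta^2+\cosh^2\!\rho\,d\zeta^2$. The form $d\zeta+i\,d\theta$ has period $z$ on the class $z\in\Lambda$. For a unit complex number $\eta$, put
\[
\alpha=(\cosh\rho-1)\re\big(\eta\,(d\zeta+i\,d\theta)\big).
\]
This form is smooth on $\HH^3$, is invariant under $\Gamma_\xi$, and vanishes along $L$. The forms $d\zeta$ and $d\theta$ are orthogonal and have norm at most $1/\sinh\rho$. Hence $|d\alpha|\leq1$.

Apply Stokes' theorem to the pullback of $\alpha$ to $C$. The geodesic boundary and the cusps contribute nothing. So $(\cosh r-1)|\re(\eta\,v(C))|\leq\area(C)$ for all $\eta$.
\end{proof}

\subsection{Main Theorem}
The next proposition is where homology enters. We state it in the generality needed for JSJ pieces. Let $c(S)$ be the sum of the classes $\partial_pS$ over the orbits of cuspidal points $p$, each represented by a loop far out in its cusp of $O$.

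\begin{prop}\label{prop:link}
Let $\xi$ be axial and let $g\in\Gamma_\xi$ be loxodromic. Let $O$ be an open subset of an oriented $3$-manifold $M$ in which the loop $g$ is null-homologous. Let $S$ be a marked surface such that $\partial_\xi S=g^n$ with $n\geq1$, and such that $c(S)$ is null-homologous in $M\smallsetminus\gamma$. Then
\[
\frac{-\chi^-(S)}{2n}\geq\frac1{500}.
\]
\end{prop}

\begin{proof}
First suppose that $\tau\geq3/4$. If $\ell\leq1$, Lemma \ref{lem:axes}(3) gives $\ell/\tau\geq\sqrt3\,\tau/(4\pi)>0.103$. If $\ell\geq1$, then $\tau\leq\ell+\pi$ and again $\ell/\tau>0.103$. Since $\ell(g^n)\geq n\ell$, Proposition \ref{prop:thick} gives the bound $0.103/51>1/500$.

Now suppose that $\tau\leq3/4$. Then $R>0$ by Lemma \ref{lem:axes}(1). By Lemma \ref{lem:reduce} we may assume that $S$ is reduced and pleated. Fix $r<R$, and put $V=V_r$ and $W=M\smallsetminus\mathrm{int}\,V$. The loop $g$ defines a non-zero class $[g]\in H_1(V)$ which dies in $H_1(M)$. By the Mayer--Vietoris sequence there is a class
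\[
u\in H_1(\partial V)=\Lambda
\]
which maps to $[g]$ in $H_1(V)$ and to $0$ in $H_1(W)$. In particular $\re u\neq0$, so $|u|\geq\tau$.

Let $v=v(f^{-1}(V))$. We claim that $v=nu$. The part of $S$ inside $V$ shows that $v$ maps to $n[g]$ in $H_1(V)$. So $v-nu$ is purely imaginary. The part outside $V$ shows that $v+c(S)=0$ in $H_1(W)$, so $v$ dies in $H_1(W)$. By Lemma \ref{lem:half}, $v-nu$ is a rational multiple of $u$. As $\re u\neq0$, the claim follows.

Apply Lemma \ref{lem:tube} and let $r\to R$. Together with Lemma \ref{lem:axes}(1), this gives
\[
\frac{-\chi(S)}{2n}=\frac{\area(S)}{4\pi n}\geq\frac{(\cosh R-1)\tau}{4\pi}\geq\frac{\sqrt{1-7\tau^2/12}-\tau}{4\pi}.
\]
The last expression decreases in $\tau$, and it exceeds $1/200$ at $\tau=3/4$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Gamma<\PSL$ be discrete and let $g\in\Gamma'$. Then $\scl(g)\geq1/500$, except in the following cases, where $\scl(g)=0$:
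\begin{enumerate}
\item $g$ has finite order;
\item $g$ is loxodromic and an element of $\Gamma$ exchanges the ends of its axis;
\item $g$ is parabolic and a non-trivial elliptic element of $\Gamma$ fixes its fixed point.
\end{enumerate}
In particular, if $\Gamma$ is torsion-free and $g\neq1$, then $\scl(g)\geq1/500$.
\end{thm}

\begin{proof}
Case (1) is clear. In case (2) the exchanging element is an involution which conjugates $g$ to $g^{-1}$. In case (3) the conjugates of $g$ by the powers of the elliptic element commute and have trivial product. So every homogeneous quasimorphism vanishes on $g$, and $\scl(g)=0$.

In all other cases $g$ fixes a point $\xi$ which is cuspidal or axial. An admissible surface $S$ of degree $n$ for $g$ is a marked surface with $\partial_\xi S=g^n$ and with all labels in $\Gamma\xi$. If $\xi$ is cuspidal, Proposition \ref{prop:cusp} with $a=g$ gives $\scl(g)\geq1/(4\pi)$. If $\xi$ is axial, then $c(S)=0$, and the natural homomorphism $\Gamma\to\pi_1(O)$ shows that $g$ is null-homologous in $O$. So Proposition \ref{prop:link} applies with $M=O$.
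\end{proof}

\section{Short Geodesics and Rational Genus}\label{sec:genus}

Let $K$ be a knot of finite order in the homology of a compact oriented $3$-manifold, and let $V$ be a tubular neighbourhood of $K$. The \emph{rational genus} $\|K\|$ is the infimum of $-\chi^-(F)/2n$ over embedded surfaces $F$ in the exterior of $K$, such that $\partial F\subset\partial V$ and $[\partial F]=n[K]\in H_1(V)$ with $n\geq1$ \cite{CG}. Clearly $\scl(K)\leq\|K\|$. By Gabai's theorem that singular and embedded surfaces define the same Thurston norm \cite[Corollary 6.18]{Gabai}, we may allow $F$ to be singular.

\begin{thm}\label{thm:genus}
Let $\gamma$ be a primitive closed geodesic of length $\ell$ in an orientable hyperbolic $3$-manifold $M$ of finite volume. Suppose that $\gamma$ has finite order in homology. If $\gamma$ has tube radius $R>0$, then
\[
\Big(1-\frac1{\cosh R}\Big)\|\gamma\|\leq\scl(\gamma)\leq\|\gamma\|.
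\]
If $\ell<1/16$, then $R>0$ and $1/\cosh R\leq4\sqrt\ell$.
\end{thm}

\begin{proof}
Let $S$ be obtained by reducing and pleating an admissible surface of degree $n$ for $\gamma$. Fix $r<R$ and put $V=V_r$. When counting Euler characteristic, we regard the cusps of $S$ as boundary circles inside $V$.

Cut $S$ along each circle of $f^{-1}(\partial V)$ which is null-homotopic in $\partial V$, and cap both sides with discs in $\partial V$. The resulting surface $S_1$ has $-\chi^-(S_1)\leq-\chi(S)$. Discard the components which contain none of the remaining circles. These circles divide the rest of $S_1$ into an inner part $E$, mapped to $V$, and an outer part $F$, mapped to the exterior $W$ of $V$. The boundary of $F$ has class $n[\gamma]$ in $H_1(V)$.

By Lemma \ref{lem:half}, no non-zero multiple of the meridian dies in $H_1(W)$. So no component of $F$ is a disc: its boundary would be null-homotopic in $M$, and hence such a multiple. Let $D$ be the number of discs in $E$. Then
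\[
2n\|\gamma\|\leq-\chi(F)=-\chi(E\cup F)+\chi(E)\leq-\chi(S)+D.
\]
Each disc of $E$ comes from a different component $C$ of $f^{-1}(V)$, for which $v(C)$ is a non-zero multiple of the meridian $2\pi i$. By Lemma \ref{lem:tube}, $\area(C)\geq2\pi(\cosh r-1)$. Hence $D\leq-\chi(S)/(\cosh r-1)$, and
\[
\frac{-\chi(S)}{2n}\geq\Big(1-\frac1{\cosh r}\Big)\|\gamma\|.
\]
Let $r\to R$ and take the infimum over $S$.

If $\ell<1/16$, then $\tau^2<8\ell<1/2$ by Lemma \ref{lem:axes}(3). So Lemma \ref{lem:axes}(1) gives $\cosh^2R\geq1/(2\tau^2)>1/(16\ell)>1$.
\end{proof}

\begin{cor}\label{cor:half}
Let $M$ be a hyperbolic integral homology sphere or a hyperbolic link complement in $S^3$. Every loxodromic $g\in\pi_1(M)'$ has $\scl(g)\geq1/2-2\sqrt{\ell(g)}$. The constant $1/2$ cannot be increased.
\end{cor}

\begin{proof}
We may assume that $\ell(g)<1/16$. Write $g$ as a power of a primitive geodesic $\gamma$. As $H_1(M)$ is torsion-free, $\gamma$ is null-homologous. The second homology of its exterior is spanned by boundary tori. So the relative class of each surface $F$ in the definition of $\|\gamma\|$ is $n$ times the class of a Seifert surface. The Thurston norm is linear on rays, and $\gamma$ bounds no disc. Therefore $\|\gamma\|=\genus(\gamma)-1/2\geq1/2$, and Theorem \ref{thm:genus} applies.

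The core of $1/q$-surgery on the figure-eight knot is homotopic to the longitude, which is a commutator. So its scl is at most $1/2$, while its length tends to $0$ as $q\to\infty$.
\end{proof}

\section{JSJ Decompositions}\label{sec:jsj}

The material in this section is known; see \cite{AFW,CH3}. Let $M$ be a compact orientable prime $3$-manifold with empty or toroidal boundary, and suppose that $\pi_1(M)$ is not virtually solvable. The JSJ tori are incompressible. By geometrisation, they cut $M$ into \emph{pieces} of three kinds:
\begin{itemize}
\item \emph{hyperbolic pieces}, whose interiors are hyperbolic of finite volume;
\item \emph{Seifert pieces}, by which we mean Seifert fibred spaces over hyperbolic $2$-orbifolds;
\item \emph{Klein pieces}, which are twisted interval bundles over the Klein bottle.
\end{itemize}
Two Klein pieces are never adjacent. Fibres of pieces on opposite sides of a JSJ torus have different slopes, and this holds for both fibrations of a Klein piece.

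To a piece $P$ of the first two kinds we attach a Kleinian group $\Gamma_P$ and a surjection $g\mapsto\bar g$ from $\pi_1(P)$ to $\Gamma_P$. If $P$ is hyperbolic, then $\Gamma_P=\pi_1(P)$. If $P$ is a Seifert piece with base $B$, choose a complete hyperbolic structure of finite area on the interior of $B$, and put
\[
\Gamma_P=\pi_1^{\mathrm{orb}}(B)<\mathrm{Isom}(\HH^2)<\PSL.
\]
The kernel is generated by the regular fibre. The orbifold $B$ has no reflector lines, and $\chi^{\mathrm{orb}}(B)\leq-1/42$. In both cases the components of $\partial P$ correspond to the orbits of cuspidal points.

\begin{thm}[{Clay--Forester--Louwsma \cite[Theorem 6.11]{CFL}}]\label{thm:cfl}
Let $G$ act on a tree so that segments of length five have trivial pointwise stabilisers. If $g\in G'$ fixes no point, then $\scl(g)=0$ or $\scl(g)\geq1/48$.
\end{thm}

This applies to the Bass--Serre tree of the JSJ decomposition. Suppose that $h\neq1$ fixes a segment of length five. None of its four interior vertices is hyperbolic, since cusp subgroups form a malnormal family. At an interior Seifert vertex, $h$ is a power of the fibre. So the interior vertices alternate between Seifert and Klein, and some Klein vertex lies between two interior Seifert vertices. The Klein bottle group exchanges these two, so it preserves their fibre up to sign. But the only invariant slopes on the boundary of a Klein piece are its two fibres, a contradiction.

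We will also \emph{cut} admissible surfaces $S$ for a non-trivial element along incompressible tori that miss $\partial S$. Make $S$ transverse to the tori. Compress $S$ along the circles of the preimage which are null-homotopic in the tori, and discard spheres. This does not increase $-\chi^-(S)$. The remaining circles are essential in $M$, so they divide $S$ into parts with no disc components. Then $-\chi^-(S)$ is the sum of the non-negative numbers $-\chi$ of the parts. We write $S_P$ for the part in a piece $P$.

\section{$3$-Manifold Groups}\label{sec:3mfd}

\subsection{Fibres and Tori}
Let $M$ be as in Section \ref{sec:jsj}, and suppose that all its JSJ tori separate. Let $N$ be either $M$ or one side of a JSJ torus. For a piece $P\subset N$, let $T_1,\dots,T_m$ be the components of $\partial P$ which do not lie in $\partial N$. Let $N_i$ be the side of $T_i$ which does not contain $P$.

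\begin{lemma}\label{lem:nonfibre}
Let $T$ be a component of $\partial N$, contained in the piece $P$. Let $0\neq c\in H_1(T)$. If $P$ is a Seifert piece, assume that $c$ is not a multiple of its fibre. Then $\scl_N(c)\in\{0\}\cup[1/13,\infty]$.
\end{lemma}

\begin{proof}
If $P$ is a Klein piece, then $N=P$ has amenable fundamental group, and $\scl_N(c)$ is $0$ or $\infty$. Otherwise $\bar c\in\Gamma_P$ is parabolic, with cuspidal fixed point $\xi$. Cut an admissible surface of degree $n$ for $c$ along the $T_i$. Then $S_P$ is a marked surface. Since $T$ is not one of the $T_i$, it has $\partial_\xi S_P=\bar c^{\,n}$. Proposition \ref{prop:cusp} gives $\scl_N(c)\geq1/(4\pi)>1/13$.
\end{proof}

Let $P\subset N$ be a Seifert piece with orientable base $B$, and let $\phi$ and $\phi'$ be distinct regular fibres in its interior. Let $S$ be an admissible surface for $\phi$ in $N$, cut along the $T_i$. Projection to $B$ collapses $\partial S$ to a point, so $S_P\to B$ has a well-defined degree $e(S)$. Up to sign, it equals the intersection number of $S$ with $\phi'$. For each component $T$ of $\partial P$, it also equals, up to sign, the intersection number of $\partial S_P\cap T$ with the fibre in $T$.

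\begin{lemma}\label{lem:degree}
Let $S$ be an admissible surface of degree $n$ for $\phi$.
\begin{enumerate}
\item We have $-\chi^-(S)\geq|e(S)|/42$.
\item If $e(S)=0$, then $\phi$ has finite order in some $H_1(N_j)$. Moreover, $\scl_N(\phi)=0$ or $-\chi^-(S)/2n\geq1/13$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A proper map of degree $e$ from a compact surface $\Sigma$ to a compact connected hyperbolic surface $\Sigma'$ satisfies $-\chi^-(\Sigma)\geq|e\,\chi(\Sigma')|$, by Kneser's inequality. Pass to a finite cover of $B$ which is a surface, pull back $S_P$, and cap the circles over $\partial S$ with discs. This gives $-\chi(S_P)\geq|e(S)\,\chi^{\mathrm{orb}}(B)|$.

(2) The part of $S$ in $N_i$ has boundary class $n_i\phi\in H_1(T_i)$ for some $n_i\in\Z$. Since $S$ has intersection number zero with $\phi'$, we get $n\phi=\sum n_i\phi$ in $H_1(P\smallsetminus\phi')$. The fibre has infinite order in this group, because the base is orientable and not closed. So $n=\sum n_i$. In particular some $n_j\neq0$, which proves the first claim. Also
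\[
-\chi^-(S)/2\geq\sum_{n_i\neq0}|n_i|\,\scl_{N_i}(\phi)\geq n\min_i\scl_{N_i}(\phi).
\]
Fibres of adjacent pieces have different slopes, so Lemma \ref{lem:nonfibre} applies to $\phi$ in each $N_i$. Hence the minimum is zero or at least $1/13$. If it is zero, then $\scl_N(\phi)=0$.
\end{proof}

\begin{prop}\label{prop:torus}
Let $T$ be a JSJ torus or a boundary component of $M$, and let $g\in H_1(T)$ be null-homologous in $M$. Then $\scl_M(g)=0$ or $\scl_M(g)\geq1/13$.
\end{prop}

\begin{proof}
First we claim that the conclusion of Lemma \ref{lem:nonfibre} also holds for multiples of the fibre $\phi$ of a Seifert piece $P$. If the base is non-orientable, then $\phi$ is conjugate to $\phi^{-1}$ and $\scl_N(\phi)=0$. If it is orientable, then every admissible surface for $\phi$ has $e(S)=0$, because $P$ has a boundary torus in $\partial N$. So Lemma \ref{lem:degree}(2) proves the claim. This settles the case $T\subset\partial M$.

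Let $T$ be a JSJ torus with sides $M_1$ and $M_2$, and let $K_i$ be the kernel of $H_1(T)\to H_1(M_i)$. Then
\[
\scl_M(g)=\inf\{\scl_{M_1}(d_1)+\scl_{M_2}(d_2)\mid d_1+d_2=g,\ d_i\in K_i\otimes\Q\}.
\]
Here $\leq$ is the triangle inequality, and $\geq$ follows by pushing $g$ into $M_1$ and cutting admissible surfaces along $T$; compare \cite{CH3}. By the Mayer--Vietoris sequence, $g=c_1+c_2$ with \emph{integral} classes $c_i\in K_i$.

If $K_1\cap K_2=0$, then necessarily $d_i=c_i$, and each summand is $0$ or at least $1/13$. Otherwise $K_1$ and $K_2$ span the same line by Lemma \ref{lem:half}, and this line contains $g$. The infimum is then $\min_i\scl_{M_i}(g)$, which is again $0$ or at least $1/13$.
\end{proof}

\begin{prop}\label{prop:vertical}
Let $P\subset M$ be a Seifert piece. Let $g\in\pi_1(P)$ be null-homologous in $M$, with $\bar g$ of finite order. Then $\scl_M(g)=0$ or $\scl_M(g)\geq1/84$.
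\end{prop}

\begin{proof}
Up to conjugacy $g=x^k$, where $x$ is a fibre of multiplicity $q\geq1$ and $x^q=\phi$. So $\scl(g)=|k|\,\scl(\phi)/q$. We may assume that $k\neq0$ and that the base is orientable. All fibres of $P$ then have finite order in $H_1(M)$, so their linking numbers are well defined in $\Q$. Choose $\phi'$ disjoint from $x$. Since $g$ is null-homologous,
\[
\lk(g,\phi')=\frac kq\lk(\phi,\phi')\in\Z.
\]
An admissible surface $S$ of degree $n$ for $\phi$ has $e(S)=\pm n\lk(\phi,\phi')$. If this linking number is non-zero, Lemma \ref{lem:degree}(1) gives $\scl(g)\geq|\lk(g,\phi')|/84\geq1/84$.

Suppose that it is zero. By Lemma \ref{lem:degree}(2), $\scl(\phi)$ is $0$ or at least $1/13$, and $\phi$ has finite order in some $H_1(N_j)$. It suffices to show that $q$ divides $k$, and we may assume that $q>1$.

Define a homomorphism $\pi_1^{\mathrm{orb}}(B)\to\Q/\Z$ on the standard generators. Send the loop around the cone point under $x$ to $1/q$, the boundary loop under $T_j$ to $-1/q$, and all other generators to $0$. Let $\psi\colon H_1(P)\to\Q/\Z$ be its pullback. Then $\psi(x)$ has order $q$, and $\psi$ vanishes on $\phi$ and on $H_1(T_i)$ for $i\neq j$. By Lemma \ref{lem:half}, the kernel of $H_1(T_j)\to H_1(N_j)$ lies in $\Z\phi$. As $\Q/\Z$ is divisible, $\psi$ extends over $N_j$. Extend it by zero over the other $N_i$. Now $\psi$ is defined on $H_1(M)$, so $k\psi(x)=\psi(g)=0$ and $q$ divides $k$.
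\end{proof}

\subsection{The Gap}

\begin{thm}\label{thm:3mfd}
Let $M$ be a compact connected orientable $3$-manifold whose boundary is empty or a union of tori. Suppose that all JSJ tori of the prime summands of $M$ separate. Then every $g\in\pi_1(M)'$ has $\scl(g)=0$ or $\scl(g)\geq1/500$.
\end{thm}

\begin{proof}
The prime decomposition splits $\pi_1(M)$ as a free product. If $g$ is not conjugate into a factor, apply Theorem \ref{thm:cfl}. Each factor is a retract, so an element of it has the same scl there, and is null-homologous there if it is so in $M$. Hence we may assume that $M$ is prime. We may also assume that $\pi_1(M)$ is not virtually solvable and that $g\neq1$. By Theorem \ref{thm:cfl} for the JSJ tree, we may assume that $g\in\pi_1(P)$ for a piece $P$. There are five cases.

\emph{(i) $P$ is a Klein piece, or $\bar g$ is parabolic.} Then $g^2$ is conjugate into a component of $\partial P$. By Proposition \ref{prop:torus}, $\scl(g)$ is $0$ or at least $1/26$.

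\emph{(ii) $P$ is hyperbolic and $g$ is loxodromic.} The attracting fixed point $\xi$ of $g$ is axial, as $\Gamma_P$ is torsion-free. Cut an admissible surface of degree $n$ for $g$ along $\partial P$. Then $S_P$ is a marked surface with $\partial_\xi S_P=g^n$. The rest of $S$ shows that $c(S_P)$ is null-homologous in $M\smallsetminus\gamma$. Proposition \ref{prop:link}, with $O$ the interior of $P$, gives $\scl(g)\geq1/500$.

\emph{(iii) $P$ is a Seifert piece and $\bar g$ has finite order.} This is Proposition \ref{prop:vertical}.

\emph{(iv) $P$ is a Seifert piece and $\bar g$ is loxodromic with an axial fixed point $\xi$.} The element $\bar g^2$ translates without rotation, so $\tau\leq2\ell(\bar g)$. Proposition \ref{prop:thick}, applied to $S_P$, gives $\scl(g)\geq1/102$.

\emph{(v) $P$ is a Seifert piece, $\bar g$ is loxodromic, and some $\bar h\in\Gamma_P$ exchanges the ends of its axis.} Then $hgh^{-1}=g^{-1}\phi^k$ for some $k$, where $\phi$ is the regular fibre. In particular $\phi^k$ is null-homologous in $M$. The group $\langle g,\phi\rangle$ is amenable, so every homogeneous quasimorphism takes the same value on $g^2$ and on $\phi^k$. Hence $\scl(g)=\scl(\phi^k)/2$. By Proposition \ref{prop:vertical} this is $0$ or at least $1/168$.
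\end{proof}

Every torus in a rational homology sphere separates. So the theorem applies to these manifolds and to all link exteriors in them. We finish by showing that the hypothesis on the tori is needed.

\begin{exmp}\label{exmp:nonsep}
Let $P$ be the exterior of a hyperbolic link with two components of linking number $\pm1$, such as the two-bridge link $b(14,3)$. Both boundary tori $T^\pm$ include into $P$ by isomorphisms on $H_1$. Use these to identify $H_1(T^\pm)$ with $\Z^2$, and write $x^\pm\in H_1(T^\pm)$ for the class of $x\in\Z^2$. For the standard basis $e_1,e_2$, the number $K=\scl_P(e_1^--e_1^+)$ is finite.

For $q\geq1$ put $\sigma=(1,q)$ and $Ax=x+\det(x,\sigma)\sigma$. Then $A\in\mathrm{SL}_2(\Z)$. Glue $T^-$ to $T^+$ so that $x^-$ is identified with $(Ax)^+$. This gives a closed orientable manifold $M_q$ with one JSJ torus, which does not separate. In this torus,
\[
e_2^--e_2^+=-\sigma^+,\qquad e_1^--e_1^+=q\sigma^+.
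\]
The first equation shows that $\sigma^+\in\pi_1(M_q)'$. The second shows that $\scl(\sigma^+)\leq K/q$.

On the other hand $\scl(\sigma^+)>0$. Indeed, cutting an admissible surface of degree $n$ gives a marked surface in $P$ whose boundary classes $a^-$ and $b^+$ satisfy $Aa+b=n\sigma$. So $\max(|a|,|b|)\geq\epsilon n$ for some $\epsilon>0$ depending only on $q$, and Proposition \ref{prop:cusp} applies at the corresponding cusp. Thus the groups $\pi_1(M_q)$ have no common gap.
\end{exmp}

\end{document}
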